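\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsfonts,amsmath}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\Af{\mathbb{A}_{\mathrm{fin}}}
\def\bK{\mathbf{K}}
\def\one{\mathbf{1}}
\def\fg{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\fh{\mathfrak{h}}
\def\fo{\mathfrak{o}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cU{\mathcal{U}}
\def\sG{\mathsf{G}}
\def\sT{\mathsf{T}}
\def\dd{\mathrm{d}}
\def\bsl{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
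\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title[Class numbers of generic tori]{The indivisibility of class numbers of generic tori and Weyl group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be an irreducible Weyl group, and consider Galois extensions $L/\Q$ with group $\{\pm1\}W$ and complex conjugation $-1$.
The Cohen--Lenstra--Martinet conjecture predicts that, for each good prime $p$, the part of the $p$-class group of $L$ belonging to the reflection representation is trivial for infinitely many $L$.
For type $A_1$ this is Hartung's theorem.
We prove the prediction for every root system and every good prime, with local conditions and a power lower bound for the number of fields.
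This includes the types $F_4$, $E_6$, $E_7$ and $E_8$, where the representation is not induced from a proper subgroup.
The result comes from a theorem on maximal tori of semisimple groups.
For example, the compact form of $E_8$ over $\Q$ has infinitely many non-isomorphic generic maximal tori whose class numbers are prime to any given prime.
The proof uses the trace formula of the Lie algebra modulo $p$ and an exact evaluation of two $\ell$-adic orbital integrals.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s1}

Our aim in this paper is to prove an indivisibility theorem for class groups of number fields whose Galois group is a Weyl group.
Hartung \cite{Hartung} showed that, for an odd prime $p$, infinitely many imaginary quadratic fields have class number prime to $p$.
Kohnen and Ono \cite{KO} gave a lower bound for their number.
Local conditions were added by Bruinier \cite{Bruinier}, Wiles \cite{Wiles}, and Beckwith, Raum and Richter \cite{BRR}, among others.

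The conjecture of Cohen, Lenstra and Martinet \cite{CM} predicts the same phenomenon for any Galois group, separately for each isotypic component of the class group (see \cite{WW} for a modern formulation).
Beyond the quadratic case, even the existence of infinitely many fields with trivial component is seldom known.
For $p=2$ and $p=3$ some families can be treated by counting orbits, as in \cite{DH,Bhargava,HSV}.
For general $p$, Naito \cite{Naito}, Takai \cite{Takai} and Ho\`ang \cite{Hoang} treated relative class numbers of CM quadratic extensions of a fixed totally real field, under conditions on $p$.
The components in these last works are induced from quadratic characters.

We settle the existence question for the reflection representation of every Weyl group, when complex conjugation acts as $-1$.
The main cases are $F_4$, $E_6$, $E_7$ and $E_8$, where this representation is primitive.
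Extensions with these groups are known to exist in abundance (see \cite{JKZ} for $E_8$).
To our knowledge, the indivisibility was not known for them for any good prime.

For the proof, we realize the component as the class group of a maximal torus in a group $G$ with $G(\R)$ compact.
The class numbers of these tori are the global coefficients in the trace formula for the Lie algebra of $G$.
With a Gaussian at the real place, this formula becomes a theta series.
The $q$-expansion principle then shows that its divisibility by $p$ is not affected by a Fourier transform at a prime $\ell\neq p$.
The main step is to find two test functions at $\ell$ whose Fourier transforms have orbital integrals prime to $p$.
They allow us to replace a torus by one with any desired Frobenius class at $\ell$, without losing the indivisibility.
We start from a product of one-dimensional tori and repeat this operation until the Galois group contains $W$.

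\subsection{Weyl group extensions}\label{s11}

Let $R$ be an irreducible reduced root system of rank $r$ in a $\Q$-vector space $V$.
Let $W$ be its Weyl group and $\kappa$ its Coxeter number.
We set
\[
\Gamma=\{\pm1\}W\subset\GL(V),\qquad
e=\frac{r}{|\Gamma|}\sum_{\gamma\in\Gamma}\Tr(\gamma^{-1}|V)\,\gamma,\qquad
\delta=\frac{1}{3|R|(\kappa+2)} .
\]
Thus $e$ is the central idempotent of $\Q[\Gamma]$ attached to $V$.
A prime $p$ is called \emph{good} if it does not divide $|\Gamma|/r$.
These are the good primes for $e$ in the sense of Cohen and Martinet.
They are odd, and they include all primes not dividing $|W|$.
For the exceptional types they are as follows.

\begin{center}
\begin{tabular}{|c|ccccc|}\hline
$R$ & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\ \hline
good primes & $p\geq5$ & $p\geq5$ & $p\geq7$ & $p\geq7$ & $p\geq11$\\ \hline
\end{tabular}
\end{center}

For a number field $L$, we write $\Cl(L)_p$ for the $p$-part of its class group and $\rad(L)$ for the product of the primes ramified in $L$.
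The next theorem is a consequence of Theorem \ref{tmain} (main theorem).

\begin{thm}\label{t11}
Let $p$ be a good prime.
For large $x$, there are $\gg x^\delta/\log x$ Galois extensions $L/\Q$ with $\rad(L)\leq x$ which admit an isomorphism $\rho:\Gal(L/\Q)\to\Gamma$ such that
\begin{itemize}
\item[(i)] $\rho$ sends complex conjugation to $-1$,
\item[(ii)] $e\Cl(L)_p=0$.
\end{itemize}
Moreover, let $S$ be a finite set of primes and let $K$ be an imaginary quadratic field of class number prime to $p$, with $K\neq\Q(\sqrt{-3})$ if $p=3$.
The same lower bound holds if we also require that
\begin{itemize}
\item[(iii)] for each $v\in S$, the decomposition groups at $v$ act on $V$ through the quadratic character of $K$.
\end{itemize}
The implied constant depends on $R$, $p$, $S$ and $K$.
\end{thm}

By \cite[Theorem A]{BRR}, the field $K$ may be taken split at any given finite set of odd primes.
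These primes then split completely in $L$.
Taking $K$ non-split at $p$ instead, we obtain the vanishing of Iwasawa invariants.

\begin{cor}\label{c12}
Let $p$ be a good prime.
\begin{itemize}
\item[(i)] For infinitely many $L$ as in Theorem \ref{t11}, we have $e\Cl(L_n)_p=0$ for every layer $L_n$ of the cyclotomic $\Z_p$-extension of $L$.
\item[(ii)] If $r\geq2$ and $p\nmid|W|$, then the Artin $L$-value $L(0,\rho)$ is a $p$-adic unit for every $(L,\rho)$ as in Theorem \ref{t11}.
\end{itemize}
\end{cor}

\subsection{Generic tori}\label{s12}

For a torus $T$ over $\Q$, let $T^c$ be the maximal compact subgroup of its group $T(\Af)$ of finite adelic points, and set
\[
\Cl(T)=T(\Q)\bsl T(\Af)/T^c,\qquad h(T)=|\Cl(T)|.
\]
A maximal torus of a semisimple group over $\Q$ is called \emph{generic} if the image of the Galois group in the automorphism group of its character lattice contains the absolute Weyl group.
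For tori we can also treat primes which are not good.

\begin{thm}\label{t13}
Let $G$ be a non-trivial simply connected semisimple group over $\Q$ such that $G(\R)$ is compact.
For all but finitely many primes $p$, the group $G$ has infinitely many non-isomorphic generic maximal tori $T$ with $p\nmid h(T)$.
If $G$ is absolutely simple of type $G_2$, $F_4$ or $E_8$, then this holds for every prime $p$.
\end{thm}

\subsection{Some remarks on the proof}

Several ingredients come from earlier work.
Waldspurger \cite{Waldspurger} used Poisson summation on Lie algebras to compare local Fourier transforms of orbital integrals.
Bruinier \cite{Bruinier} used the $q$-expansion principle to impose local conditions on coefficients modulo $p$, and our argument for type $A_1$ is close to his and to that of \cite{KO}.
Forcing genericity by Frobenius conditions is a method of Prasad and Rapinchuk \cite{PrR}.
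The elements in Section \ref{s42} are the Lie algebra form of the affine generic data of Gross and Reeder \cite{GR}.
Vanishing statements like Lemma \ref{lvan} are familiar from the character theory of supercuspidal representations (cf.\ \cite{AD,DeR}).

We do not pass directly from one unramified torus at $\ell$ to another.
The orbital integral for such a passage is a sum over many points of the building, and we have no control of it modulo $p$.
We go through a ramified torus instead.
In both of the resulting steps only one point of the building contributes, and its contribution is a Green function at a regular unipotent element.

The conjecture predicts that (ii) of Theorem \ref{t11} holds with probability $\prod_{j\geq1}(1-p^{-j})$.
We do not prove that it holds for a positive proportion of fields, and we obtain no information on the other isotypic components.
We have not tried to optimize $\delta$.

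\section{Preliminaries}\label{s2}

\subsection{Notation}\label{s21}

From now on, $G$ is a non-trivial simply connected semisimple group over $\Q$ such that $G(\R)$ is compact.
We denote its center by $Z$, its Lie algebra by $\fg$, its rank by $r$, its absolute root system by $R$ (not necessarily irreducible), and its Weyl group by $W$.
We write $|Z|$ for the order of $Z(\overline\Q)$, and we put $d=\dim G$ and $N=|R|/2$.
We fix a prime $p$, an extension of $\ord_p$ to $\overline\Q\subset\mathbb C$, and an embedding $\overline\Q\to\overline\Q_v$ for each prime $v$.

The form $B(X,Y)=-\Tr(\ad X\ad Y)$ is positive definite on $\fg(\R)$.
Set $Q(X)=B(X,X)/2$.
Choose a lattice $\fg(\Z)$ which is closed under the bracket and on which $Q$ is integral.
Let $\chi=(\chi_1,\dots,\chi_r)$ be homogeneous generators of $\Q[\fg]^G$ with integral coefficients.
We write $d_i=\deg\chi_i$ and $\kappa=\max_i d_i$.
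Let $D(X)$ be the coefficient of $t^r$ in $\det(t-\ad X)$.
It is an invariant polynomial of degree $2N$.
An element $X$ is called \emph{regular} if $D(X)\neq0$, and then its centralizer $T_X$ is a maximal torus.
The term ``regular nilpotent'' keeps its usual meaning.

We fix a finite set $S_0$ of primes containing $p$.
We take it so large that $G$ extends to a semisimple group scheme over $\Z[S_0^{-1}]$ with Lie algebra $\fg(\Z)[S_0^{-1}]$, that $B$ is perfect on this module, and that the $\chi_i$ generate the invariants over $\Z[S_0^{-1}]$.
We also put into $S_0$ all primes below a bound depending only on $R$.
In particular, each $v\notin S_0$ satisfies $v>|R|$ and $v\nmid|W|$, and it is large enough for Theorem \ref{tSK} below.

For a maximal torus $T$ of $G$ over $\Q$, let $L_T$ be its splitting field.
The group $\Gamma_T=\Gal(L_T/\Q)$ acts faithfully on $X^*(T)$.
So it is a subgroup of $\Aut(R)$, well defined up to $W$-conjugacy.
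Its image in $\Aut(R)/W$ does not depend on $T$.
Since $T(\R)$ is compact, complex conjugation is the element $-1\in\Gamma_T$.

\subsection{Class groups of tori}\label{s22}

Let $\ker^1(\Q,T)$ be the group of everywhere locally trivial classes in $H^1(\Q,T)$.
We set
\[
m(T)=h(T)\,|\ker^1(\Q,T)|,\qquad w(T)=|T(\Q)\cap T^c| .
\]
The number $w(T)$ is finite when $T(\R)$ is compact.
If $L_T/\Q$ is cyclic, then $\ker^1(\Q,T)=0$ by Tate--Nakayama duality (cf.\ \cite[Section 6.3]{PR}).

\begin{lem}\label{lcl}
Suppose that $\Gamma_T$ acts absolutely irreducibly on $X^*(T)\otimes\Q$, with central idempotent $e$, and that $p\nmid|\Gamma_T|/r$.
Put $\Lambda=X^*(T)\otimes\Z_{(p)}$.
Then $eM\cong\Hom_{\Gamma_T}(\Lambda,M)^{\oplus r}$ for every $\Z_{(p)}[\Gamma_T]$-module $M$, and
\[
e\Cl(L_T)_p\cong\Cl(T)_p^{\oplus r}.
\]
\end{lem}
\begin{proof}
By Schur orthogonality, $A\mapsto \frac{r}{|\Gamma_T|}\sum_\gamma\Tr(A\gamma^{-1})\gamma$ is an isomorphism from $\End(\Lambda)$ onto $e\Z_{(p)}[\Gamma_T]$.
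Hence $e\Z_{(p)}[\Gamma_T]\cong\Lambda^{\oplus r}$.
This gives the first assertion, and it shows that $\Lambda$ is projective.
Write $L=L_T$, and apply the exact functor $\Hom_{\Gamma_T}(X^*(T),-)\otimes\Z_{(p)}$ to
\[
L^\times\times\widehat{\mathcal O}_L^\times\longrightarrow (L\otimes\Af)^\times\longrightarrow\Cl(L)\longrightarrow0 .
\]
The first two terms become the localizations of $T(\Q)\times T^c$ and $T(\Af)$.
Therefore $\Cl(T)_p\cong\Hom_{\Gamma_T}(\Lambda,\Cl(L)_p)$.
\end{proof}

\subsection{Haar measures and orbital integrals}\label{s23}

For each prime $v$ we shall choose an open compact subgroup $\bK_v$ of $G(\Q_v)$.
Unless stated otherwise, $\bK_v=G(\Z_v)$ for $v\notin S_0$.
We give $\bK_v$ the volume $1$.
For a torus $T$ over $\Q_v$, we give the maximal compact subgroup $T^c_v$ of $T(\Q_v)$ the volume $1$.
For a regular $X\in\fg(\Q_v)$ with centralizer $T$ and for $\varphi\in C_c^\infty(\fg(\Q_v))$, set
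\[
O_X(\varphi)=\int_{T(\Q_v)\bsl G(\Q_v)}\varphi(\Ad(g^{-1})X)\,\dd g .
\]
If $\varphi$ is $\bK_v$-invariant, then this is the finite sum
\begin{equation}\label{eint}
O_X(\varphi)=\sum_{g\in T(\Q_v)\bsl G(\Q_v)/\bK_v}[T_v^c:T(\Q_v)\cap g\bK_vg^{-1}]\;\varphi(\Ad(g^{-1})X).
\end{equation}
In particular, $O_X(\varphi)\in\Z$ if $\varphi$ is also $\Z$-valued.
We write $\one_U$ for the characteristic function of a set $U$.

\begin{lem}\label{lloc}
Let $X\in\fg(\Q_v)$ be regular, with centralizer $T$.
\begin{itemize}
\item[(i)] Suppose that $v\notin S_0$, $X\in\fg(\Z_v)$ and $D(X)\in\Z_v^\times$.
Then $T$ extends to a maximal torus of $G$ over $\Z_v$.
Every $X'\in\fg(\Z_v)$ with $\chi(X')=\chi(X)$ is $G(\Z_v)$-conjugate to $X$, and $O_X(\one_{\fg(\Z_v)})=1$.
\item[(ii)] For any $v$, there are an open compact subgroup $\bK_v$ and a $\bK_v$-invariant open compact neighborhood $\Omega$ of $X$ with the following properties.
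Every $X'\in\Omega$ is regular, and $T_{X'}$ is $G(\Q_v)$-conjugate to $T$.
If also $\chi(X')=\chi(X)$, then $X'$ is $\bK_v$-conjugate to $X$.
Finally, $O_X(\one_\Omega)=1$.
\end{itemize}
\end{lem}
\begin{proof}
In (i), the centralizer of $X$ over $\Z_v$ is a maximal torus, and the transporter from $X$ to $X'$ is a torsor under it.
This torsor has a $\Z_v$-point by Lang's theorem and Hensel's lemma.

For (ii), take $\bK_v\supset T_v^c$.
Let $\omega$ be an open compact neighborhood of $X$ in the regular set of $\Lie(T)(\Q_v)$ on which $\chi$ is injective.
Set $\Omega=\Ad(\bK_v)\omega$.
This set is open, because $(g,Y)\mapsto\Ad(g)Y$ is submersive on $G(\Q_v)\times\omega$.

In both cases only $g=1$ contributes to \eqref{eint}, and the index is $1$.
\end{proof}

\section{Class numbers and theta series}\label{s3}

For a $\overline\Q$-valued function $\Psi\in C_c^\infty(\fg(\Af))$, we set
\[
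\theta(\Psi)=\sum_{X\in\fg(\Q)}\Psi(X)\,q^{Q(X)}\qquad(q^t=\exp(2\pi i t\tau),\ \ \mathrm{Im}\,\tau>0).
\]
Let $\Phi=\bigotimes_v\varphi_v$ be $\overline\Q$-valued, where each $\varphi_v$ is $\bK_v$-invariant and $\varphi_v=\one_{\fg(\Z_v)}$ for almost all $v$.
Put $\bK=\prod_v\bK_v$, and let $g_1,\dots,g_n$ represent $G(\Q)\bsl G(\Af)/\bK$.
We define
\begin{equation}\label{etheta}
\Theta(\Phi)=\int_{G(\Q)\bsl G(\Af)}\theta(\Phi\circ\Ad(g^{-1}))\,\dd g
=\theta\Big(\sum_{j=1}^n\frac{\Phi\circ\Ad(g_j^{-1})}{|G(\Q)\cap g_j\bK g_j^{-1}|}\Big).
\end{equation}

\subsection{The geometric expansion}

\begin{lem}\label{lorb}
Let $X\in\fg(\Q)$ be regular, with centralizer $T$.
The $G(\Q)$-orbits of elements $X'\in\fg(\Q)$ with $\chi(X')=\chi(X)$ correspond bijectively to the elements of the group
\[
\ker\big(H^1(\Q,T)\to H^1(\R,T)\big).
\]
Such an $X'$ is $G(\Q_v)$-conjugate to $X$ if and only if its class is trivial at $v$.
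Its centralizer is isomorphic to $T$ over $\Q$.
\end{lem}
\begin{proof}
The fiber of $\chi$ through $X$ is $G/T$.
So its rational orbits are parametrized by the kernel of $H^1(\Q,T)\to H^1(\Q,G)$, and similarly over each completion.
The map $H^1(\Q,G)\to H^1(\R,G)$ is injective, since $G$ is simply connected \cite[Theorem 6.6]{PR}.
The map $H^1(\R,T)\to H^1(\R,G)$ has trivial kernel, since invariants separate the orbits of a compact group.
This proves the first two assertions.
The last one holds because $T$ is commutative.
\end{proof}

We call two regular elements of $\fg(\Q)$ \emph{equivalent} if they are $G(\Q_v)$-conjugate for all primes $v$.

\begin{prop}\label{pgeo}
If one of the $\varphi_v$ is supported on regular elements, then
\[
\Theta(\Phi)=\sum_X\frac{m(T_X)}{w(T_X)}\prod_vO_X(\varphi_v)\;q^{Q(X)},
\]
where $X$ runs over the equivalence classes of regular elements of $\fg(\Q)$.
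Only finitely many classes contribute to each power of $q$.
\end{prop}
\begin{proof}
We unfold the integral in \eqref{etheta}.
The $G(\Q)$-orbit of $X$ contributes
\[
\vol(T_X(\Q)\bsl T_X(\Af))\prod_vO_X(\varphi_v)\,q^{Q(X)},
\]
and the volume is $h(T_X)/w(T_X)$.
By Lemma \ref{lorb}, the equivalence class of $X$ consists of $|\ker^1(\Q,T_X)|$ orbits, which all give the same contribution.
The finiteness follows from \eqref{etheta}, since $Q$ is positive definite.
\end{proof}

\subsection{Fourier transforms modulo $p$}

Let $\ell\notin S_0$, and fix a character $\psi$ of $\Q_\ell$ with kernel $\Z_\ell$.
For $\varphi\in C_c^\infty(\fg(\Q_\ell))$, set
\[
\widehat\varphi(X)=\int_{\fg(\Q_\ell)}\varphi(Y)\,\psi(B(X,Y))\,\dd Y,\qquad \vol(\fg(\Z_\ell))=1 .
\]
We denote by $\cF_\ell$ the corresponding partial Fourier transform on $C_c^\infty(\fg(\Af))$.

Consider series $f=\sum a_tq^t$ with $t\in M^{-1}\Z_{\geq0}$, whose coefficients lie in a number field and have bounded denominators.
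Put $\ord_pf=\min_t\ord_pa_t$.
By Gauss's lemma, $\ord_p(f^2)=2\ord_pf$.
If $t$ is the first exponent at which the minimum is attained for $f$, then $2t$ is the first one for $f^2$.
We need the following two facts for a holomorphic modular form $f\neq0$ of this kind, of weight $k\in\Z_{>0}$ and principal level $M$.
\begin{itemize}
\item[(a)] If $\gamma\in\SL(2,\Z)$ is upper triangular modulo the $p$-part of $M$, then $\ord_p(f|_k\gamma)=\ord_pf$.
This is \cite[VII, Corollaire 3.12]{DRa}; see also \cite[Section 2]{ABR}.
\item[(b)] The minimum $\ord_pf$ is attained at some $t\leq kM^3/12$.
This follows from Sturm's theorem \cite{Sturm}.
\end{itemize}

\begin{prop}\label{pfou}
\begin{itemize}
\item[(i)] For $\ell\notin S_0$, we have $\ord_p\Theta(\cF_\ell\Phi)=\ord_p\Theta(\Phi)$.
\item[(ii)] Let $A$ be a positive integer such that $\Phi$ is supported on $A^{-1}\fg(\widehat\Z)$ and is invariant under translation by $A\fg(\widehat\Z)$.
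If $\Theta(\Phi)\neq0$, then $\ord_p\Theta(\Phi)$ is attained at an exponent $t\ll A^6$.
The constant depends only on $\fg(\Z)$.
\end{itemize}
\end{prop}
\begin{proof}
The transform $\cF_\ell$ commutes with the action of $G(\Af)$.
By \eqref{etheta}, it is enough for (i) to compare $\theta(\Psi)$ and $\theta(\cF_\ell\Psi)$ for an arbitrary $\Psi$.
The square $\theta(\Psi)^2$ is the theta series of $\Psi\otimes\Psi$ on the quadratic space $\fg\oplus\fg$ of even dimension $2d$.
Let $\varpi=\bigotimes_v\varpi_v$ be the Weil representation of $\SL(2,\widehat\Z)$ for this space \cite{Weil}.
For $\gamma\in\SL(2,\Z)$, the form $\theta(\Psi)^2|_d\gamma$ is the theta series of $\varpi(\gamma)^{-1}(\Psi\otimes\Psi)$.
For one of the matrices $\iota=\pm\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, the operator $\varpi_\ell(\iota)^{-1}$ is a root of unity times $\cF_\ell\otimes\cF_\ell$.

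Choose $M$ such that the principal congruence subgroup of level $M$ in $\SL(2,\widehat\Z)$ fixes $\Psi\otimes\Psi$.
Take $\gamma\in\SL(2,\Z)$ congruent to $\iota$ modulo the $\ell$-part of $M$ and to $1$ modulo the remaining part.
Then $\theta(\Psi)^2|_d\gamma$ is a root of unity times $\theta(\cF_\ell\Psi)^2$.
Since $\ell\neq p$, assertion (i) follows from (a).

For (ii), let $M_0$ be the level of $\fg(\Z)$.
The function $\Phi\circ\Ad(g_j^{-1})$ is a function on the discriminant group of a lattice in the genus of $A\fg(\Z)$.
Such a lattice has level $M_0A^2$.
Hence $\Theta(\Phi)^2$ has weight $d$ and principal level $M_0A^2$, and we apply (b).
\end{proof}

\section{Orbital integrals of Fourier transforms}\label{s4}

In this section we fix a prime $\ell\notin S_0$.
The letter $F$ denotes a sufficiently large finite unramified extension of $\Q_\ell$, with ring of integers $\fo$.

\subsection{Parahoric subgroups and Green functions}\label{s41}

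We use the standard facts on buildings and filtrations in \cite{Tits,MP}.
Let $\cB(F)$ be the building of $G(F)$.
Its set $\cB$ of Galois fixed points is the building of $G(\Q_\ell)$.
Since $G$ is simply connected, the stabilizer $G_x$ of $x\in\cB$ is a parahoric subgroup.
Let $G_{x,s}$ and $\fg_{x,s}$ be the Moy--Prasad filtrations, normalized by $\ell\fg_{x,s}=\fg_{x,s+1}$.
We have $G_x/G_{x,0+}=\sG_x(\F_\ell)$ and $\fg_{x,0}/\fg_{x,0+}=\Lie(\sG_x)(\F_\ell)$ for a connected reductive group $\sG_x$.
The form $B$ induces perfect pairings
\begin{equation}\label{epair}
\fg_{x,s}/\fg_{x,s+}\times\fg_{x,-s}/\fg_{x,(-s)+}\longrightarrow\F_\ell .
\end{equation}

Choose a Borel subgroup of $G$ over $\Z_\ell$ and a maximal torus $H$ in it, with Lie algebra $\fh$.
Let $\Delta$ be the set of simple roots of $H$ over $F$, and let $\Delta^{\max}$ be the set of highest roots of the irreducible components of $R$.
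We identify the apartment of $H$ over $F$ with $X_*(H)\otimes\R$, so that the origin is the point fixed by $G(\fo)$.
The closed alcove
\[
C=\{y\mid \alpha(y)\geq0\ \ (\alpha\in\Delta),\quad \beta(y)\leq1\ \ (\beta\in\Delta^{\max})\}
\]
meets every $G(F)$-orbit in $\cB(F)$ in exactly one point.
Every $G(\Q_\ell)$-orbit in $\cB$ meets $C$.

For a reductive group $\sG$ over $\F_\ell$, let $N(\sG)$ be the number of its positive roots, and put $\varepsilon(\sG)=(-1)^{\mathrm{rk}_{\F_\ell}\sG}$.
Let $x\in C\cap\cB$.
The Iwahori subgroup attached to $C$ maps onto the group of $\F_\ell$-points of a Borel subgroup of $\sG_x$, whose maximal torus is the reduction of $H$.
So its index in $G_x$ is $|\sG_x(\F_\ell)|\,\ell^{-N(\sG_x)}|H(\F_\ell)|^{-1}$.
Comparing with the origin, we get
\begin{equation}\label{evol}
\varepsilon(\sG_x)=\varepsilon(G_{\F_\ell}),\qquad
\frac{\vol(G_x)\,\ell^{N(\sG_x)}}{|\sG_x(\F_\ell)|}=\frac{\ell^N}{|G(\F_\ell)|}.
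\end{equation}

\begin{thm}[Springer, Kazhdan, Deligne and Lusztig]\label{tSK}
Let $\sG$ be a connected reductive group over $\F_\ell$, where $\ell$ is large in terms of its root datum.
Let $B$ be a non-degenerate invariant symmetric bilinear form on $\Lie(\sG)$, and let $\overline\psi$ be a non-trivial character of $\F_\ell$.
If $X\in\Lie(\sG)(\F_\ell)$ is regular semisimple with centralizer $\sT$, and $Y\in\Lie(\sG)(\F_\ell)$ is regular nilpotent, then
\[
\sum_{X'\in\Ad(\sG(\F_\ell))X}\overline\psi(B(X',Y))=\varepsilon(\sG)\,\varepsilon(\sT)\,\ell^{N(\sG)} .
\]
\end{thm}

Indeed, for any nilpotent $Y$ the sum equals the right hand side times the value of the Green function of $\sT$ at $\exp Y$ (see \cite{Springer,Kazhdan} and the appendix of \cite{KV}).
At a regular unipotent element this value is $1$ \cite[Theorem 9.16]{DL}.
Only finitely many root data occur among the groups $\sG_x$.
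So the theorem applies to all of them by our choice of $S_0$.

\subsection{Affine generic elements}\label{s42}

Choose an $\fo$-basis $U_\alpha$ of each root space of $H$ in $\fg(\fo)$.
By Hilbert's Theorem 90, we may assume that $\Gal(F/\Q_\ell)$ permutes the $U_\alpha$.
Let $\cA$ be the set of elements $Y_H+\sum_\alpha y_\alpha U_\alpha$ of $\fg(\fo)$ such that
\[
Y_H\in\ell\fh(\fo),\quad y_\alpha\in\ell\fo\ \ (\alpha<0),\quad y_\alpha\in\fo^\times\ \ (\alpha\in\Delta),\quad y_{-\beta}\in\ell\fo^\times\ \ (\beta\in\Delta^{\max}).
\]
Let $I\subset G(F)$ be the Iwahori subgroup attached to $C$.
The first two conditions define the Lie algebra of the pro-unipotent radical of $I$.
On each simple factor, its first Moy--Prasad quotient is the sum of the simple affine root lines, and $I$ acts on this quotient through $H(\fo/\ell\fo)$.
The last two conditions say that all coordinates in this quotient are non-zero.
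Hence $\cA$ is stable under $I$.
We set
\[
Y_0=\sum_{\alpha\in\Delta}U_\alpha+\ell\sum_{\beta\in\Delta^{\max}}U_{-\beta},\qquad
\cE_0=Y_0+\ell^2\fg(\Z_\ell),\qquad \cE=\Ad(G(\Z_\ell))\cE_0 .
\]
Then $\cE_0\subset\cA\cap\fg(\Z_\ell)$.

\begin{lem}\label{lgen}
\begin{itemize}
\item[(i)] Let $Y\in\cA$ and $x\in C$.
Then $Y\in\fg(F)_{x,0}$, and its image in $\fg(F)_{x,0}/\fg(F)_{x,0+}$ is regular nilpotent.
If $g\in G(F)$ and $\Ad(g)Y\in\fg(F)_{x,0}$, then $g$ fixes $x$.
\item[(ii)] We have $\vol(\cE)=\ell^az^{-1}|G(\F_\ell)|$ for some $a\in\Z$ and some divisor $z$ of $|Z|$.
\end{itemize}
\end{lem}
\begin{proof}
Let $y$ be a point of the apartment of $H$.
An element $Y_H+\sum y_\alpha U_\alpha$ with $Y_H\in\fh(\fo)$ lies in $\fg(F)_{y,0}$ if and only if $\ord_\ell(y_\alpha)+\alpha(y)\geq0$ for all $\alpha$.
For an element of $\cA$, this is equivalent to $y\in C$.
Now $I$ preserves $\cA$, fixes $C$ pointwise, and moves any point of $\cB(F)$ into the apartment.
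Therefore
\[
\{y\in\cB(F)\mid Y\in\fg(F)_{y,0}\}=C\qquad(Y\in\cA).
\]
If $\Ad(g)Y\in\fg(F)_{x,0}$, then $g^{-1}x\in C$, and so $g^{-1}x=x$.
The simple roots of the reductive quotient at $x$ are the simple affine roots vanishing at $x$.
The image of $Y$ lies in the nilradical of the corresponding Borel subalgebra and has non-zero coordinates at these roots.
So it is regular nilpotent, and (i) is proved.

For (ii), let $J$ be the stabilizer of $Y_0$ modulo $\ell^2$ in $G(\Z/\ell^2\Z)$.
Then $\vol(\cE)=\ell^{-2d}|G(\Z/\ell^2\Z)|/|J|$.
The kernel of reduction to $G(\F_\ell)$ is an $\ell$-group.
The centralizer of a regular nilpotent element in $G(\F_\ell)$ is the product of $Z(\F_\ell)$ and an $\ell$-group.
Hence $|J|$ is a power of $\ell$ times a divisor of $|Z|$.
\end{proof}

\subsection{Vanishing of an integral over a parahoric subgroup}\label{s43}

We consider regular elements $X\in\fg(\Q_\ell)$ satisfying the following condition.

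\begin{cond}\label{cunr}
The torus $T=T_X$ splits over an unramified extension, and $\alpha(X)$ is a unit for every root $\alpha$ of $T$.
\end{cond}

Let $x$ be a Galois fixed point of the apartment of $T$ over $F$, and put $\ft=\Lie(T)$.
Each $\fg(F)_{x,s}$ is the direct sum of its intersections with $\ft(F)$ and with the root spaces of $T$.
Since $\ell\nmid|Z|$, the element $X$ lies in $\fg_{x,0}$.
Its image in $\Lie(\sG_x)$ is regular semisimple, and its centralizer there is the reduction $\sT$ of $T$.

\begin{lem}\label{lvan}
Let $X$ and $x$ be as above.
Let $Y\in\fg(\Q_\ell)$, and suppose that the eigenvalues of $\ad Y$ are integral.
If $Y\notin\fg_{x,0}$, then
\[
\int_{G_x}\psi\big(\ell^{-1}B(\Ad(k)X,Y)\big)\,\dd k=0 .
\]
\end{lem}
\begin{proof}
Take $s>0$ such that $Y\in\fg_{x,-s}\setminus\fg_{x,(-s)+}$.
The $G_x$-conjugates of $X$ satisfy the same assumptions with the same $x$.
So it suffices to show that the integral over $G_{x,s}$ vanishes.
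Let $A$ be the image of $k\in G_{x,s}$ under $G_{x,s}/G_{x,s+}\cong\fg_{x,s}/\fg_{x,s+}$.
Then $\Ad(k)X\equiv X+[A,X]$ modulo $\fg_{x,s+}$.
Thus the integrand is a constant times
\[
\psi\big(\ell^{-1}B(A,[X,Y])\big).
\]
By \eqref{epair}, the integral vanishes unless $[X,Y]\in\fg_{x,(-s)+}$.

Assume that this relation holds.
All $\alpha(X)$ are units, so the root components of $Y$ lie in $\fg(F)_{x,(-s)+}$.
Therefore the component $Y_\ft$ of $Y$ in $\ft$ has depth exactly $-s$.
It follows that $s$ is an integer and that $\ell^sY_\ft$ has non-zero reduction.
Hence $\alpha(\ell^sY_\ft)$ is a unit for some root $\alpha$.
The operators $\ad(\ell^sY)$ and $\ad(\ell^sY_\ft)$ preserve the filtration at $x$ and agree on its graded pieces.
So $\ad(\ell^sY)$ has a unit eigenvalue.
This contradicts the assumption on $Y$.
\end{proof}

\subsection{The non-vanishing terms}\label{s44}

\begin{prop}\label{pA}
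Suppose that $X$ satisfies Condition \ref{cunr} and that $T=T_X$ is anisotropic over $\Q_\ell$.
With $a$ and $z$ as in Lemma \ref{lgen}, we have
\[
O_{\ell^{-1}X}(\widehat{\one_\cE})=\varepsilon(G_{\F_\ell})\,\varepsilon(\sT)\,\ell^{a+N}z^{-1}\,|\sT(\F_\ell)| .
\]
The value does not change if $X$ is replaced by any $X'\in\fg(\Q_\ell)$ with $\chi(X')=\chi(X)$.
\end{prop}
\begin{proof}
After conjugating $X$, we may assume that the point $x$ of Section \ref{s43} lies in $C$.
The group $T(\Q_\ell)$ is compact of volume $1$.
Hence
\[
O_{\ell^{-1}X}(\widehat{\one_{\cE_0}})=\sum_{g\in G_x\bsl G(\Q_\ell)}\int_{\cE_0}\int_{G_x}\psi\big(\ell^{-1}B(\Ad(k)X,\Ad(g)Y)\big)\,\dd k\,\dd Y .
\]
By Lemma \ref{lvan}, the inner integral vanishes unless $\Ad(g)Y\in\fg_{x,0}$.
By Lemma \ref{lgen}~(i), this leaves only $g=1$, and the image of $Y$ in $\Lie(\sG_x)$ is regular nilpotent.
Theorem \ref{tSK} and \eqref{evol} show that the inner integral for $g=1$ is
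\[
\vol(G_x)\,\frac{|\sT(\F_\ell)|}{|\sG_x(\F_\ell)|}\,\varepsilon(\sG_x)\varepsilon(\sT)\,\ell^{N(\sG_x)}
=\varepsilon(G_{\F_\ell})\varepsilon(\sT)\,\ell^N\frac{|\sT(\F_\ell)|}{|G(\F_\ell)|}.
\]
The set $\cE$ is a disjoint union of conjugates of $\cE_0$.
So $O_{\ell^{-1}X}(\widehat{\one_\cE})$ is this number times $\vol(\cE)$, and the formula follows from Lemma \ref{lgen}~(ii).
Finally, $X'$ has the same root values as $X$ and an isomorphic centralizer.
So the same formula holds for $X'$.
\end{proof}

For $X\in\fg(\Z_\ell)$ with $D(X)\in\Z_\ell^\times$, we set
\[
\cU_X=\ell^{-1}\Ad(G(\Z_\ell))\big(X+\ell\fg(\Z_\ell)\big).
\]

\begin{prop}\label{pB}
Let $Y\in\cE$ be regular.
\begin{itemize}
\item[(i)] The torus $T_Y$ is ramified, and every prime divisor of $|H^1(\Q_\ell,T_Y)|$ divides $\ell|Z|$.
\item[(ii)] For every $Y'\in\fg(\Q_\ell)$ with $\chi(Y')=\chi(Y)$, we have $O_{Y'}(\widehat{\one_{\cU_X}})=\pm\ell^N$.
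The sign depends only on $X$.
\end{itemize}
\end{prop}
\begin{proof}
We may assume that $Y\in\cE_0$.
Lemma \ref{lgen}~(i), applied at the origin, gives $T_Y(F)\subset G(\fo)$.
Thus $T_Y(F)$ is compact for every $F$, and $T_Y$ is ramified.
The reduction of $T_Y(F)$ centralizes a regular nilpotent element.
So only primes dividing $\ell|Z|$ divide the order of the profinite group $T_Y(F)$.
The group $H^1(\Q_\ell,T_Y)$ is finite, and its elements become trivial over the maximal unramified extension.
Hence it equals $H^1(\Gal(F/\Q_\ell),T_Y(F))$ for large $F$.
This proves (i).

The $G(\Q_\ell)$-orbit of $Y'$ is given by a cocycle $(t_\gamma)$ of $\Gal(F/\Q_\ell)$ with values in $T_Y(F)\subset G(\fo)$.
By Lang's theorem, $t_\gamma=k^{-1}\gamma(k)$ for some $k\in G(\fo)$.
We may therefore assume that $Y'=\Ad(k)Y$.
Then $Y'$ lies in $\fg(\Z_\ell)$ and has regular nilpotent reduction.
By Lemma \ref{lgen}~(i), we have $\Ad(g^{-1})Y'\in\fg(\Z_\ell)$ only for $g\in G(\Z_\ell)$.

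The function $\widehat{\one_{\cU_X}}$ is $G(\Z_\ell)$-invariant and is supported on $\fg(\Z_\ell)$.
Consequently
\[
O_{Y'}(\widehat{\one_{\cU_X}})=\widehat{\one_{\cU_X}}(Y')=\sum_{X'}\psi(\ell^{-1}B(X',Y')),
\]
where $X'$ runs over the $G(\F_\ell)$-orbit of the reduction of $X$.
Now (ii) follows from Theorem \ref{tSK}.
\end{proof}

\section{Indivisibility for generic maximal tori}\label{s5}

Let $T$ be a maximal torus of $G$ over $\Q$.
We call a prime $\ell\neq p$ \emph{admissible} for $T$ if it satisfies the following condition.

\begin{cond}\label{cadm}
The prime $\ell$ is unramified in $L_T$, its Frobenius element $\sigma\in\Gamma_T$ lies in $\{\pm1\}W$, and
\[
p\nmid\det(1-\sigma\mid X^*(T))\,\det(\ell-\sigma\mid X^*(T)).
\]
\end{cond}

The condition depends only on the Frobenius class of $\ell$ in $L_T(\mu_p)$.
So, by Chebotarev's theorem, the admissible primes have positive density as soon as there is one of them.
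If $\ell$ is admissible, then $T$ is anisotropic over $\Q_\ell$, and
\begin{equation}\label{eadm}
|H^1(\Q_\ell,T)|=|\det(1-\sigma)|,\qquad |\sT(\F_\ell)|=|\det(\ell-\sigma)|
\end{equation}
are prime to $p$.
In particular, $T(\Q_\ell)$ has no element of order $p$.

\subsection{Change of a local condition}\label{s51}

\begin{prop}\label{pstep}
Let $X\in\fg(\Q)$ be regular, with centralizer $T$.
Let $S$ be a finite set of primes containing a prime $\ell_0$ admissible for $T$.
Let $\ell\notin S\cup S_0$, and let $\cU$ be a $G(\Z_\ell)$-invariant open compact subset of $\fg(\Q_\ell)$.
Assume that
\begin{itemize}
\item[(a)] $p\nmid|H^1(\Q_\ell,T)|$,
\item[(b)] $O_{X'}(\widehat{\one_\cU})$ has the same value for all $X'\in\fg(\Q_\ell)$ with $\chi(X')=\chi(X)$, and this value is a $p$-adic unit.
\end{itemize}
Then there is a regular $Y\in\fg(\Q)$ such that
\begin{itemize}
\item[(1)] $Y$ is $G(\Q_\ell)$-conjugate to an element of $\cU$,
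\item[(2)] $T_Y$ is $G(\Q_v)$-conjugate to $T$ for all $v\in S$,
\item[(3)] $\ord_pm(T_Y)\leq\ord_pm(T)$.
\end{itemize}
\end{prop}
\begin{proof}
Choose a finite set $\Sigma\supset S\cup S_0$ with $\ell\notin\Sigma$, such that $X\in\fg(\Z_v)$ and $D(X)\in\Z_v^\times$ for all $v\notin\Sigma\cup\{\ell\}$.
Choose a prime $u\notin\Sigma\cup\{\ell\}$ and an integer $j\geq1$.
We define $\Phi=\bigotimes\varphi_v$ as follows.
For $v\in\Sigma$, we take $\bK_v$ and $\varphi_v=\one_{\Omega_v}$ from Lemma \ref{lloc}~(ii).
At $u$, we take the characteristic function of
\[
\{X'\in\fg(\Z_u)\mid\chi(X')\equiv\chi(X)\bmod u^j\}.
\]
We put $\varphi_\ell=\one_\cU$, and $\varphi_v=\one_{\fg(\Z_v)}$ at all other primes.
Proposition \ref{pgeo} applies to both $\Phi$ and $\cF_\ell\Phi$.
For every contributing element $X'$, the torus $T_{X'}$ is conjugate to $T$ over $\Q_{\ell_0}$.
Hence $p\nmid w(T_{X'})$.

We compute the coefficient of $q^{Q(X)}$ in $\Theta(\cF_\ell\Phi)$.
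There is a positive integer $b$, prime to $u$ and independent of $j$, such that $\cF_\ell\Phi$ is supported on $b^{-1}\fg(\widehat\Z)$ and $bX\in\fg(\Z)$.
Suppose that $X'$ contributes to this coefficient.
Then $b^{d_i}(\chi_i(X')-\chi_i(X))$ is an integer divisible by $u^j$.
Since $Q$ is positive definite and $Q(X')=Q(X)$, this integer is $O((b^2Q(X))^{\kappa/2})$.
We take $j$ so that
\begin{equation}\label{ej}
u^j>c\,(b^2Q(X))^{\kappa/2},
\end{equation}
where $c$ is a large constant depending only on $\chi$ and $Q$.
Then $\chi(X')=\chi(X)$.

By Lemma \ref{lloc}, $X'$ is conjugate to $X$ at every $v\neq\ell$, and all its orbital integrals at these primes equal $1$.
Conversely, every $X'$ conjugate to $X$ at all $v\neq\ell$ contributes, by (b).
By Lemma \ref{lorb}, the equivalence classes of such $X'$ correspond to the elements of a subgroup of $H^1(\Q_\ell,T)$.
Their number $n$ is prime to $p$ by (a).
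Therefore the coefficient is
\[
n\,\frac{m(T)}{w(T)}\,O_X(\widehat{\one_\cU}),
\]
and its valuation is $\ord_pm(T)$.

Proposition \ref{pfou}~(i) now gives $\ord_p\Theta(\Phi)\leq\ord_pm(T)$.
Take the first coefficient of $\Theta(\Phi)$ at which $\ord_p\Theta(\Phi)$ is attained.
By Proposition \ref{pgeo}, it contains a term
\[
\frac{m(T_Y)}{w(T_Y)}\prod_vO_Y(\varphi_v)
\]
of valuation at most $\ord_pm(T)$.
The orbital integrals are non-zero, which gives (1) and (2).
They are integers by \eqref{eint}, and $p\nmid w(T_Y)$.
This gives (3).
\end{proof}

\begin{prop}\label{ptwo}
Assume that $p\nmid|Z|$.
Let $T$ be a maximal torus of $G$, and let $S$ be a finite set of primes containing a prime admissible for $T$.
Let $\mathcal T$ be the set of maximal tori $T'$ which are $G(\Q_v)$-conjugate to $T$ for all $v\in S$ and satisfy $\ord_pm(T')\leq\ord_pm(T)$.
The following holds for every sufficiently large prime $\ell$ admissible for $T$.
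\begin{itemize}
\item[(i)] There is $T'\in\mathcal T$ such that $\ell$ ramifies in $L_{T'}$ and $\rad(L_{T'})\ll\ell^{6N(\kappa+2)}$.
The constant does not depend on $\ell$.
\item[(ii)] For each conjugacy class $\mathcal C$ of $W$, there is $T''\in\mathcal T$, unramified at $\ell$, whose Frobenius element at $\ell$ lies in $\{\pm1\}\mathcal C$.
\end{itemize}
\end{prop}
\begin{proof}
Fix a regular element $X_1\in\Lie(T)(\Q)\cap\fg(\Z)$.
For a large admissible $\ell$, it satisfies Condition \ref{cunr}.
By Proposition \ref{pA} and \eqref{eadm}, the assumptions of Proposition \ref{pstep} hold for $X=\ell^{-1}X_1$ and $\cU=\cE$.
We obtain a regular $Y\in\fg(\Q)$, conjugate into $\cE$ at $\ell$, with $T'=T_Y\in\mathcal T$.
This torus is ramified at $\ell$ by Proposition \ref{pB}~(i).

To bound $\rad(L_{T'})$, we follow the choices in the proof of Proposition \ref{pstep}.
We can take $\Sigma$ and $u$ independent of $\ell$.
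For $v\in\Sigma$, we fix $\bK_v$ and a neighborhood $\Omega_{v,1}$ for $X_1$, and we put $\Omega_v=\ell^{-1}\Omega_{v,1}$.
Note that $\ell$ is a unit at $v$.
The function $\widehat{\one_\cE}$ is supported on $\ell^{-2}\fg(\Z_\ell)$, so we can take $b\ll\ell^2$.
Since $Q(X)=\ell^{-2}Q(X_1)$, we can satisfy \eqref{ej} with $u^j\ll\ell^\kappa$.
Hence Proposition \ref{pfou}~(ii) applies to $\Phi$ with $A\ll\ell^{\kappa+2}$, and
\[
Q(Y)\ll\ell^{6(\kappa+2)}.
\]
Moreover, $\Phi$ is supported on $b_1^{-1}\fg(\widehat\Z)$ for an integer $b_1$ independent of $\ell$.
Thus $b_1^{2N}D(Y)$ is a non-zero integer of size $O(Q(Y)^N)$.
By Lemma \ref{lloc}~(i), every prime ramified in $L_{T'}$ lies in $\Sigma$ or divides this integer.
This proves (i).

The Frobenius element of $T$ at $\ell$ lies in $\epsilon W$ for a sign $\epsilon$.
By Lang's theorem, every $W$-conjugacy class in $\epsilon W$ is the Frobenius class of a maximal torus of $G$ over $\F_\ell$.
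Choose such a torus for the class $\epsilon\mathcal C$.
Since $\ell>\deg D$, its Lie algebra has an $\F_\ell$-point at which $D$ does not vanish.
Let $X_2\in\fg(\Z_\ell)$ be a lift of this point.
By Proposition \ref{pB}, we can apply Proposition \ref{pstep} to the element $Y$ and the set $\cU=\cU_{X_2}$.
The resulting torus $T''$ lies in $\mathcal T$.
By Lemma \ref{lloc}~(i), it is unramified at $\ell$ with Frobenius class $\epsilon\mathcal C$.
\end{proof}

\subsection{Initial tori}\label{s52}

\begin{lem}\label{lemb}
Let $R$ be an irreducible reduced root system with weight lattice $P$.
Let $\rho_0:\Gal(\overline\Q/\Q)\to\Aut(R)$ be a continuous homomorphism sending complex conjugation to $-1$.
Then there are a simply connected group $G$ over $\Q$ of type $R$, with $G(\R)$ compact, and a maximal torus $T_0$ of $G$, such that the Galois group acts on $X^*(T_0)=P$ by $\rho_0$.
\end{lem}
\begin{proof}
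Let $G^*$ be the quasi-split simply connected group determined by the composite of $\rho_0$ with $\Aut(R)\to\Aut(R)/W$.
By the theorem of Gille \cite{Gille} and Raghunathan \cite{Raghunathan}, every lift of this composite to $\Aut(R)$ is the type of a maximal torus of $G^*$.
Let $T_0\subset G^*$ have type $\rho_0$.

The group $T_0(\R)$ is compact, so some Cartan involution of $G^*$ over $\R$ fixes $T_0$ pointwise.
It is the conjugation by an element $t\in(T_0/Z)(\R)$ with $t^2=1$.
The twist of $G^*$ over $\R$ by the cocycle $t$ is compact.
The map $H^1(\Q,T_0/Z)\to H^1(\R,T_0/Z)$ is surjective \cite[Proposition 6.17]{PR}.
We twist $G^*$ by a cocycle lifting the class of $t$.
This does not change $T_0$.
\end{proof}

\begin{lem}\label{lnorm}
Let $K$ be a CM field with maximal real subfield $K^+$.
Let $T_K$ be the norm one torus of $K/K^+$, regarded as a torus over $\Q$.
Then $\Cl(T_K)$ is a quotient of $\Cl(K)$.
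\end{lem}
\begin{proof}
By Hilbert's Theorem 90, $y\mapsto y/\overline y$ maps the finite ideles of $K$ onto $T_K(\Af)$.
It sends $K^\times$ into $T_K(\Q)$ and $\widehat{\mathcal O}_K^\times$ into $T_K^c$.
\end{proof}

\subsection{Main theorem}\label{s53}

\begin{thm}\label{tmain}
Let $G$ be a non-trivial simply connected semisimple group over $\Q$ with $G(\R)$ compact, and let $p$ be a prime not dividing $|Z|$.
Let $T_0$ be a maximal torus of $G$ which has an admissible prime, and let $S$ be a finite set of primes.
Consider the generic maximal tori $T$ of $G$ which are $G(\Q_v)$-conjugate to $T_0$ for all $v\in S$ and satisfy
\[
\ord_pm(T)\leq\ord_pm(T_0).
\]
For large $x$, the number of their splitting fields $L_T$ with $\rad(L_T)\leq x$ is $\gg x^\delta/\log x$, where $\delta=1/(3|R|(\kappa+2))$.
\end{thm}
\begin{proof}
We add to $S$ a prime admissible for $T_0$.
It remains admissible for all the tori constructed below, since they are conjugate to $T_0$ at this prime.
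So each of them has admissible primes of positive density.

Let $\mathcal C_1,\dots,\mathcal C_k$ be the conjugacy classes of $W$.
We construct tori $T_i$ and primes $\ell_i$ by induction.
Apply Proposition \ref{ptwo}~(ii) to the torus $T_{i-1}$, the set $S\cup\{\ell_1,\dots,\ell_{i-1}\}$, the class $\mathcal C_i$, and a large prime $\ell_i$ admissible for $T_{i-1}$.
Let $T_i$ be the resulting torus.
Then $\ord_pm(T_k)\leq\ord_pm(T_0)$, and the Frobenius element of $T_k$ at $\ell_i$ lies in $\{\pm1\}\mathcal C_i$ for every $i$.

Put $S'=S\cup\{\ell_1,\dots,\ell_k\}$.
Let $T$ be any maximal torus conjugate to $T_k$ at all primes in $S'$.
Since $-1\in\Gamma_T$, the subgroup $\Gamma_T\cap W$ meets every conjugacy class of $W$.
A finite group is not the union of the conjugates of a proper subgroup.
Hence $W\subset\Gamma_T$, that is, $T$ is generic.

Finally, we apply Proposition \ref{ptwo}~(i) to $T_k$ and $S'$.
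Let $y=c'x^\delta$ with a small constant $c'>0$.
The interval $[y/2,y]$ contains $\gg x^\delta/\log x$ primes $\ell$ admissible for $T_k$.
Each of them gives a torus $T$ with the required properties such that $\ell\mid\rad(L_T)$ and $\rad(L_T)\leq x$.
An integer at most $x$ has only a bounded number of prime divisors in $[y/2,y]$.
So each field occurs a bounded number of times, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t11}]
If no field $K$ is prescribed, we take $K=\Q(\sqrt{-1})$.
Apply Lemma \ref{lemb} to the quadratic character of $K$, with values in $\{\pm1\}\subset\Aut(R)$.
We obtain $G$ and $T_0\cong T_K^r$.
By Lemma \ref{lnorm} and $\ker^1(\Q,T_0)=0$, we have $p\nmid m(T_0)$.

We have $|W|=r!\,n_1\cdots n_r\,|Z|$, where the $n_i$ are the coefficients of the highest root \cite[Chapter VI, Section 2]{Bourbaki}.
Hence $|Z|$ divides $|\Gamma|/r$, and $p\nmid|Z|$.
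Since $p$ is odd, a prime $\ell\neq p$ is admissible for $T_0$ if it is inert in $K$ and $\ell\not\equiv-1\bmod p$.
If $K\not\subset\Q(\mu_p)$, there is an inert prime $\ell\equiv1\bmod p$.
Otherwise $K=\Q(\sqrt{-p})$ with $p\geq7$, and we take $\ell$ to be a quadratic non-residue modulo $p$ different from $-1$.

Thus Theorem \ref{tmain} applies.
For each torus $T$ which it provides, $\Gamma_T$ contains $W$ and has the same image in $\Aut(R)/W$ as $\{\pm1\}$.
So $\Gamma_T=\Gamma$, and $L=L_T$ satisfies (i) and (iii).
Since $p\nmid h(T)$, assertion (ii) follows from Lemma \ref{lcl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t13}]
Let $T_0$ be any maximal torus of $G$, and let $p$ be a prime not dividing $2|Z|\,m(T_0)\rad(L_{T_0})$.
Then $L_{T_0}\cap\Q(\mu_p)=\Q$.
So there is a prime $\ell\equiv1\bmod p$ with Frobenius element $-1$.
It is admissible, and the first assertion follows from Theorem \ref{tmain}.

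Let $G$ be of type $G_2$, $F_4$ or $E_8$.
Then $Z=1$ and $\Aut(G)=G$.
By the Hasse principle, $G$ is the only group of its type over $\Q$ which is compact over $\R$.
So the tori of Lemma \ref{lemb} lie in $G$.
For odd $p$, we use $T_0=T_K^r$ with $K=\Q(\sqrt{-1})$, as above.

Let $p=2$.
The Coxeter number of $R$ is divisible by $3$, and the exponents are prime to $3$.
Hence a suitable power $\eta$ of a Coxeter element satisfies $\eta^2+\eta+1=0$ on $P$.
Put $K=\Q(\mu_7)$, and apply Lemma \ref{lemb} to an isomorphism $\Gal(K/\Q)\cong\langle-1\rangle\times\langle\eta\rangle$.
The lattice $P$ is free over $\Z[\eta]\cong\Z[\mu_3]$.
The group ring of $\langle\eta\rangle$ over $\Z_{(2)}$ is $\Z_{(2)}\times\Z_{(2)}[\mu_3]$.
Therefore $X^*(T_0)\otimes\Z_{(2)}$ is a direct summand of $X^*(T_K^{r/2})\otimes\Z_{(2)}$.
Since $\Cl$ is an additive functor on tori, $\Cl(T_0)_2$ is a direct summand of $\Cl(T_K)_2^{\oplus r/2}$.
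This group is trivial by Lemma \ref{lnorm}, because $K$ has class number one.
As $K/\Q$ is cyclic, $m(T_0)$ is odd.
For an odd prime $\ell$ with Frobenius element $\eta$, the two determinants in Condition \ref{cadm} are $3^{r/2}$ and $(\ell^2+\ell+1)^{r/2}$.
Both are odd, so Theorem \ref{tmain} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c12}]
For (i), take $K=\Q(\sqrt{-1})$ if $p\equiv3\bmod4$, and $K=\Q(\sqrt{-p})$ otherwise.
Then $p$ does not split in $K$, and the class number of $K$ is less than $p$ by Dirichlet's formula.
Let $L$ be given by Theorem \ref{t11} with $S=\{p\}$.
The decomposition groups at $p$ are equal to $\{\pm1\}$.
So the primes above $p$ are totally ramified in $L_\infty=\bigcup_nL_n$, and $\Gal(L_\infty/\Q)=\Gamma\times\Z_p$.

Let $M_\infty$ be the maximal unramified abelian pro-$p$ extension of $L_\infty$, and put $\mathfrak X=\Gal(M_\infty/L_\infty)$.
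Let $M$ be the maximal abelian extension of $L$ in $M_\infty$.
The quotient of $\Gal(M/L)$ by its inertia groups at $p$ is $\Cl(L)_p$.
Each of these inertia groups is stable under $-1\in\Gamma$ and injects into $\Gal(L_\infty/L)$.
So $-1$ acts trivially on it, and $e$ kills it.
Hence $e\Gal(M/L)=0$.
The subgroup $\Gal(M/L_\infty)$ is the module of $\Z_p$-coinvariants of $\mathfrak X$.
Nakayama's lemma gives $e\mathfrak X=0$.
Each $\Cl(L_n)_p$ is a quotient of $\mathfrak X$, so (i) follows.

For (ii), let $\pi$ be a rational representation of $\Gamma$ on which $-1$ acts as $-1$, and let $\Lambda_\pi$ be a $\Z_p[\Gamma]$-lattice in $\pi\otimes\Q_p$.
The number $L(0,\pi)$ is rational and non-zero by the Siegel--Klingen theorem and the functional equation.
We claim that
\[
\ord_pL(0,\pi)=\ord_p|\Hom_\Gamma(\Lambda_\pi,\Cl(L)_p)|-\ord_p|\Hom_\Gamma(\Lambda_\pi,\mu_{p^\infty}(L))| .
\]
Both sides are additive in $\pi$, since $p\nmid|\Gamma|$.
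By Artin's induction theorem, it suffices to treat the minus part of $\Q[\Gamma/\Gamma']$ for subgroups $\Gamma'$ not containing $-1$.
In that case the claim is the $p$-part of the relative class number formula for the CM field $L^{\Gamma'}$.

Now take $\pi=V$.
By Lemma \ref{lcl}, the first term vanishes because $e\Cl(L)_p=0$.
The second term vanishes by the same lemma, because $\mu_{p^\infty}(L)$ is cyclic and $r\geq2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} J. Adler and S. DeBacker, Murnaghan--Kirillov theory for supercuspidal representations of tame general linear groups, J. Reine Angew. Math. 575 (2004).

\bibitem{ABR} S. Ahlgren, O. Beckwith and M. Raum, Scarcity of congruences for the partition function, arXiv:2006.07645.

\bibitem{BRR} O. Beckwith, M. Raum and O. K. Richter, Imaginary quadratic fields with $\ell$-torsion-free class groups and specified split primes, arXiv:2305.19272.

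\bibitem{Bhargava} M. Bhargava, The density of discriminants of quartic rings and fields, Ann. of Math. 162 (2005).

\bibitem{Bourbaki} N. Bourbaki, Groupes et alg\`ebres de Lie, Chapitres IV--VI, Hermann, 1968.

\bibitem{Bruinier} J. H. Bruinier, Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms, Duke Math. J. 98 (1999).

\bibitem{CM} H. Cohen and J. Martinet, \'Etude heuristique des groupes de classes des corps de nombres, J. Reine Angew. Math. 404 (1990).

\bibitem{DH} H. Davenport and H. Heilbronn, On the density of discriminants of cubic fields II, Proc. Roy. Soc. London Ser. A 322 (1971).

\bibitem{DeR} S. DeBacker and M. Reeder, Depth-zero supercuspidal $L$-packets and their stability, Ann. of Math. 169 (2009).

\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, Ann. of Math. 103 (1976).

\bibitem{DRa} P. Deligne and M. Rapoport, Les sch\'emas de modules de courbes elliptiques, Lecture Notes in Math. 349, Springer, 1973.

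\bibitem{Gille} P. Gille, Type des tores maximaux des groupes semi-simples, J. Ramanujan Math. Soc. 19 (2004).

\bibitem{GR} B. H. Gross and M. Reeder, Arithmetic invariants of discrete Langlands parameters, Duke Math. J. 154 (2010).

\bibitem{Hartung} P. Hartung, Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by 3, J. Number Theory 6 (1974).

\bibitem{HSV} W. Ho, A. Shankar and I. Varma, Odd degree number fields with odd class number, Duke Math. J. 167 (2018).

\bibitem{Hoang} T. Ho\`ang, Relative class numbers of CM extensions: valuation bounds and indivisibility, arXiv:2611.36495.

\bibitem{JKZ} F. Jouve, E. Kowalski and D. Zywina, An explicit integral polynomial whose splitting field has Galois group $W(E_8)$, arXiv:0801.1733.

\bibitem{Kazhdan} D. Kazhdan, Proof of Springer's hypothesis, Israel J. Math. 28 (1977).

\bibitem{KV} D. Kazhdan and Y. Varshavsky, On endoscopic decomposition of certain depth zero representations, arXiv:math/0408427.

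\bibitem{KO} W. Kohnen and K. Ono, Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication, Invent. Math. 135 (1999).

\bibitem{MP} A. Moy and G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994).

\bibitem{Naito} H. Naito, Indivisibility of class numbers of totally imaginary quadratic extensions and their Iwasawa invariants, J. Math. Soc. Japan 43 (1991).

\bibitem{PR} V. Platonov and A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.

\bibitem{PrR} G. Prasad and A. Rapinchuk, Existence of irreducible $\R$-regular elements in Zariski-dense subgroups, Math. Res. Lett. 10 (2003).

\bibitem{Raghunathan} M. S. Raghunathan, Tori in quasi-split groups, J. Ramanujan Math. Soc. 19 (2004).

\bibitem{Springer} T. A. Springer, Trigonometric sums, Green functions of finite groups and representations of Weyl groups, Invent. Math. 36 (1976).

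\bibitem{Sturm} J. Sturm, On the congruence of modular forms, Lecture Notes in Math. 1240, Springer, 1987.

\bibitem{Takai} Y. Takai, Indivisibility of relative class numbers of totally imaginary quadratic extensions and vanishing of these relative Iwasawa invariants, J. Number Theory 185 (2018).

\bibitem{Tits} J. Tits, Reductive groups over local fields, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979.

\bibitem{Waldspurger} J.-L. Waldspurger, Le lemme fondamental implique le transfert, Compositio Math. 105 (1997).

\bibitem{WW} W. Wang and M. M. Wood, Moments and interpretations of the Cohen--Lenstra--Martinet heuristics, arXiv:1907.11201.

\bibitem{Weil} A. Weil, Sur certains groupes d'op\'erateurs unitaires, Acta Math. 111 (1964).

\bibitem{Wiles} A. Wiles, On class groups of imaginary quadratic fields, J. London Math. Soc. 92 (2015).

\end{thebibliography}

\end{document}
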